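\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\Wb}{\overline W}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Uniform bounds for periods]{Periods under polynomial maps: optimal bounds for split maps and uniform bounds in the plane}
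\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ghioca and Nguyen bounded, in terms of $d$ and $n$, the period of a periodic subvariety with non-constant coordinate projections under a product of $n$ disintegrated polynomials of degree at most $d$. We determine all the periods that occur, and hence the best constant for every $d$ and $n$. In dimension two we then remove the assumptions that the map is split and disintegrated. For every polynomial endomorphism of $\bA^2$ of degree $d$ that extends to $\bP^2$, a periodic curve either has period at most $c(d)$ or moves in an invariant algebraic family. The main step shows that a periodic curve whose degree is large in terms of $d$ comes from a split map or from a power map of $\Gm^2$.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $K$ of characteristic $0$, and write $F^{\circ m}$ for the $m$-th iterate of a self-map $F$. Curves and subvarieties are closed and irreducible. A subvariety $V$ is \emph{periodic} if $F^{\circ N}(V)=V$ for some $N\geq1$, and the least such $N$ is its \emph{period}. As in \cite{MS}, a polynomial of degree at least $2$ is \emph{disintegrated} unless it is linearly conjugate to a monomial or to plus or minus a Chebyshev polynomial.

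Let $f_1,\dots,f_n$ be disintegrated of degree at most $d$. Ghioca and Nguyen \cite[Theorem~1.1]{GN} proved that a periodic subvariety of $f_1\times\cdots\times f_n$ on which no coordinate is constant has period at most $c(d,n)$. They give $c(d,2)=d^{2d^4}/2$, and their recursion adds an exponential with each further variable. For $n=2$, Pakovich \cite{P2} bounded the period by the least common multiple of the orders of the symmetry groups of the two Julia sets, and so by $d^2$. Bounds for split rational maps, depending on more than the degrees, appear in \cite{BGT,P3}. Our first result is the optimal form of the theorem of Ghioca and Nguyen.

\begin{theorem}\label{thm:split}
Let $d\geq2$ and $1\leq r\leq n$, and put $\ell=\min\{r,n-r\}$. Let $f_1,\dots,f_n\in K[x]$ be disintegrated of degree at most $d$, and let $V\subset\bA^n$ be an $r$-dimensional periodic subvariety of $f_1\times\cdots\times f_n$ on which no coordinate is constant. Then the period of $V$ has the form
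\[
\lcm(m_1,\dots,m_\ell),\qquad 1\leq m_i\leq d-1.
\]
Every number of this form occurs for some such $f_1,\dots,f_n$ and $V$.
\end{theorem}

The best constant $c(d,n)$ is therefore the largest least common multiple of $\lfloor n/2\rfloor$ positive integers less than $d$. It equals $d-1$ for $n=2,3$, and $\lcm(1,\dots,d-1)$ for all large $n$.

All these results use the product structure of the map. Our main theorem shows that in the plane the uniformity holds without it. A polynomial map $F\colon\bA^2\to\bA^2$ of degree $d\geq2$ is \emph{regular} if it extends to an endomorphism of $\bP^2$. The familiar curves of large period, such as vertical lines for a split map and the lines $y=\zeta x$ for $(x^d,y^d)$, move in families preserved by the map. To make this precise, let $\bD_M$ be the projective space of effective divisors of degree $M$ on $\bP^2$. An \emph{invariant family} is a subvariety $\cT\subset\bD_M$ of positive dimension, for some $M$, which is mapped into itself by $\Gamma\mapsto d^{-m}(F^{\circ m})_*\Gamma$ for some $m\geq1$. A periodic curve $C\subset\bA^2$ is \emph{isolated} if no multiple of its closure in $\bP^2$ belongs to an invariant family.

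\begin{theorem}\label{thm:main}
For every $d\geq2$ there is a constant $c(d)$ such that, for every regular endomorphism $F$ of $\bA^2_K$ of degree $d$, every isolated periodic curve has period at most $c(d)$.

Moreover, $F$ has at most $c(d)$ isolated periodic curves, each of degree at most $c(d)$, unless $F^{\circ2}\circ\Pi=\Pi\circ(f\times g)$ for a dominant morphism $\Pi\colon\bA^2\to\bA^2$ and disintegrated polynomials $f,g$.
\end{theorem}

For a product of two disintegrated polynomials of equal degree, every periodic curve on which neither coordinate is constant is isolated (Remark~\ref{rem:split}). So Theorem~\ref{thm:main} extends the two-dimensional uniform boundedness in \cite{GN} to all regular maps. Invariant families are exactly the obstruction to a bound:

\begin{corollary}\label{cor:gap}
Let $F$ be regular of degree $d$. If $F$ has no invariant family, all its periodic curves have period at most $c(d)$. If it has one, their periods are unbounded.
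\end{corollary}

Our proof does not give an effective value of $c(d)$. It also leaves open the analogous statements for arbitrary endomorphisms of $\bP^2$ and for non-split maps in higher dimension.

Section~\ref{sec:degree} states the degree bound on which Theorem~\ref{thm:main} rests. Section~\ref{sec:tools} collects results on B\"ottcher series and open surfaces, and the degree bound is proved in Sections~\ref{sec:branch} and~\ref{sec:proofdegree}. The last two sections prove the results above. By the Lefschetz principle, we take $K=\C$ from now on.

\section{Uniform bounds for degrees of periodic curves}\label{sec:degree}

The invariant curves $y=f^{\circ m}(x)$ of $f\times f$ have unbounded degree, as do the invariant curves $x^a=y^b$ of $(x^d,y^d)$. Up to taking quotients, maps of these two kinds account for all periodic curves of large degree.

\begin{theorem}\label{thm:degree}
For every $d\geq2$ there is an integer $B(d)$ with the following property. If $F$ is a regular endomorphism of $\bA^2$ of degree $d$ and $C$ is a periodic curve with $\deg C>B(d)$, then one of the following holds.
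\begin{itemize}
\item[(a)] There is a dominant morphism $\Pi\colon\Gm^2\to\bA^2$ with $F^{\circ2}(\Pi(Z))=\Pi(Z^{d^2})$, and $C$ is the closure of the image of a torsion translate of a one-dimensional subtorus.
\item[(b)] There are a dominant morphism $\Pi\colon\bA^2\to\bA^2$ and disintegrated polynomials $f,g$ of degree $d^2$ with $F^{\circ2}\circ\Pi=\Pi\circ(f\times g)$, and $C$ is the closure of the image of a periodic curve of $f\times g$ on which neither coordinate is constant.
\end{itemize}
\end{theorem}

The closest earlier results concern a fixed map $F$. Let $F_\infty$ be its restriction to the line at infinity. When $F_\infty$ has no exceptional point, Xie \cite[Theorem~6.2]{Xie} showed that $F$ can have infinitely many periodic curves only if it is homogeneous. Zhong \cite{Zh} classified the regular maps with infinitely many periodic curves of bounded degree. Most of our work concerns curves of large degree through an exceptional point of $F_\infty$, which these results do not cover.

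Several ingredients come from elsewhere. The use of B\"ottcher series to study periodic curves follows \cite{Ng,FG,Xie}. Our weighted degrees are the monomial valuations of Favre and Jonsson \cite{FJ}, and Lemma~\ref{lem:contract} is a uniform counterpart of Xie's analysis at infinity. In Section~\ref{sec:proofdegree} we lift $C$ to finite covers of $\bA^2$, keeping its genus bounded. In one case we then use the Wronskian argument behind the function field subspace theorem \cite{Wa}, in the spirit of Corvaja and Zannier \cite{CZ}. In the other, the jet differentials of Green and Griffiths \cite{GG} and the hypertranscendence of B\"ottcher series force these covers to be ruled.

\section{Results on B\"ottcher series and open surfaces}\label{sec:tools}

The degree of a series in $\C((1/z))$ is its largest exponent, and $O(z^r)$ denotes a series of degree at most $r$. We write $\mu_q$ for the group of $q$-th roots of unity, and $\mu_{d^\infty}=\bigcup_n\mu_{d^n}$.

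A monic polynomial $f$ of degree $q\geq2$ has a unique \emph{B\"ottcher series} $\psi_f\in z+\C[[1/z]]$ with $f(\psi_f(z))=\psi_f(z^q)$. Comparing the two leading terms shows that the non-zero solutions of $\phi(z^q)=\phi(z)^q$ are the monomials $\xi z^a$ with $\xi^{q-1}=1$. Hence, for $\phi$ of positive degree,
\begin{equation}\label{eq:unique}
\phi(z^q)=f(\phi(z))\quad\Longrightarrow\quad\phi(z)=\psi_f(\xi z^a),\quad \xi^{q-1}=1.
\end{equation}
If $f$ is not disintegrated, then $\psi_f$ has the form $z+b+c/z$.

\begin{theorem}[Becker--Bergweiler \cite{BB}]\label{thm:BB}
If $f$ is disintegrated, then $\psi_f,\psi_f',\psi_f'',\dots$ are algebraically independent over $\C(z)$.
\end{theorem}

The next lemma is standard; compare \cite[Lemma~6.6]{Xie}.

\begin{lemma}\label{lem:places}
A finite self-map $H$ of an affine curve $C$ permutes the set $\Sigma$ of places at infinity and is totally ramified at each of them. Suppose that $H$ fixes $\fp\in\Sigma$ with local degree $q\geq2$. Then $|\Sigma|\leq2$, and there is a local parameter $1/z$ at $\fp$ in which $H$ is $z\mapsto z^q$. The normalization of $\C[C]$ is $\C[z^{\pm1}]$ if $|\Sigma|=2$. If $|\Sigma|=1$, it is $\C[\psi_h(z)]$ for a monic $h$ of degree $q$.
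\end{lemma}

\begin{proof}
On the smooth projective model $H^{-1}(\Sigma)=\Sigma$, which gives the first assertion. Thus $\deg H=q$, and the Riemann--Hurwitz formula gives genus $0$ and $|\Sigma|\leq2$. In a suitable coordinate with its pole at $\fp$, the map $H$ is a monic polynomial, equal to $x^q$ if $|\Sigma|=2$.
\end{proof}

\begin{lemma}\label{lem:ring}
Let $\cO\subset\C((1/z))$ be a one-dimensional algebra generated by finitely many series, not all Laurent polynomials, whose degrees are positive and have greatest common divisor $1$. If $z\mapsto z^q$ induces a finite endomorphism of $\cO$, with $q\geq2$, then $\cO\subset\C[\psi_h]$ for a monic disintegrated $h$ of degree $q$.
\end{lemma}

\begin{proof}
The given embedding defines a place at infinity, fixed with local degree $q$. The coordinate supplied by Lemma~\ref{lem:places} is a monomial $\xi z^a$, and $a=1$ by the condition on degrees. We can rescale so that $\xi=1$. The other possibilities in that lemma would give $\cO\subset\C[z^{\pm1}]$.
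\end{proof}

\begin{lemma}\label{lem:symmetry}
Let $h$ be monic and disintegrated of degree $q$, and let $\omega$ be a root of unity of order prime to $q$. If $\psi_h(\omega z)$ is algebraic over $\C(\psi_h(z))$, then $\omega$ has order at most $q-1$.
\end{lemma}

\begin{proof}
After a translation, $\psi_h$ has no constant term. Choose $N$ with $\omega^{q^N}=\omega$, and apply Lemma~\ref{lem:ring} to $\C[\psi_h(z),\psi_h(\omega z)]$ and $q^N$. Both generators have degree one, so $\psi_h(\omega z)=\omega\psi_h(z)$. Therefore $h(\omega x)=\omega^qh(x)$. As $h\neq x^q$, the order of $\omega$ is at most $q$, and it is prime to $q$.
\end{proof}

For roots of unity in $\mu_{d^\infty}$ we use the following case of a theorem of Pakovich.

\begin{theorem}[\cite{P1}]\label{thm:Pak}
Let $f$ be disintegrated. There are non-constant rational functions $\theta,\tilde f$ with $f\circ\theta=\theta\circ\tilde f$ and the following property. If $u$ is a rational function of degree at least $2$ and $f^{\circ l}(x)=u(y)$ has a component of genus $0$ for every $l\geq1$, then $u$ is a compositional left factor of $f^{\circ l}\circ\theta$ for some $l$.
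\end{theorem}

\begin{lemma}\label{lem:genus}
Let $f$ be monic and disintegrated of degree $d$, and let $G$ be a non-trivial divisible subgroup of $\mu_{d^\infty}$. Then $M=\C(\psi_f(\beta z):\beta\in G)$ contains the function field of a curve of genus at least $2$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_f$. Each $\psi(\beta z)$ is integral over $\C[\psi]$, because it has the same image as $\psi$ under an iterate of $f$. So $M$ is an increasing union of function fields of curves, one for each finite subgroup of $G$. This subgroup acts faithfully on its curve, with a fixed point. If the lemma fails, all these curves therefore have genus $0$.

Fix $\beta\in G$, and write $\C(\psi(z),\psi(\beta z))=\C(\tau)$ and $\psi=u(\tau)$. Since $G$ is divisible, $M$ is stable under $z\mapsto z^d$. Hence $(\psi(z),\tau(z^{d^l}))$ is a generic point of a component of genus $0$ of $f^{\circ l}(x)=u(y)$. In Theorem~\ref{thm:Pak}, the set $\theta^{-1}(\infty)$ is totally invariant under $\tilde f$. It is a single point, since otherwise $\tilde f^{\circ2}$ would be conjugate to a power map and \eqref{eq:unique} would make $\psi$ a Laurent polynomial. Thus $u$ has only one pole. This pole is simple because $\deg\psi=1$, so $\deg u=1$. It follows that $\psi(\beta z)-\beta\psi(z)$ is constant. As $G$ is infinite, $\psi=z+b$, a contradiction.
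\end{proof}

A \emph{log model} of an integral affine surface $W$ is a smooth projective surface $\Wb$ with a reduced simple normal crossings divisor $\Delta$ and a proper birational morphism $\Wb\setminus\Delta\to W$. Let $E_{r,m}(\log\Delta)$ be the bundle of logarithmic Green--Griffiths jet differentials of order $r$ and weighted degree $m$.

\begin{theorem}[\cite{GG,Dem}; see \cite{CDDR} for the logarithmic case]\label{thm:jets}
If $K_{\Wb}+\Delta$ is big and $\mathcal A$ is ample, then $E_{r,m}(\log\Delta)\otimes\mathcal A^{-1}$ has a non-zero section for some $r,m\geq1$.
\end{theorem}

\begin{lemma}\label{lem:fibration}
Suppose that $K_{\Wb}+\Delta$ is not big and that $\Delta$ has a component $E$ of genus at least $2$. Then there is a morphism $\rho$ from $\Wb$ onto a smooth curve, non-constant on $E$, whose general fibre is a smooth rational curve meeting $\Delta$ in at most two points. These morphisms can be chosen so that every finite surjection $W'\to W$ between two such surfaces sends the general fibre of $\rho'$ into a fibre of $\rho$.
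\end{lemma}

\begin{proof}
The minimal model program for $K_{\Wb}+\Delta$ ends with a Mori fibre space or with a semiample log canonical divisor \cite{Fuj}. By adjunction, the log canonical divisor has degree at least $2g(E)-2>0$ on the image of $E$ at every stage. So $E$ is never contracted, and in both cases we get a fibration $\rho$ over a curve, with $E$ horizontal. Let $\Gamma$ be a general fibre. In the first case $(K_{\Wb}+\Delta)\cdot\Gamma<0$, so $\Gamma$ is rational, $\Delta\cdot\Gamma=1$, and the base is isomorphic to $E$. In the second case $(K_{\Wb}+\Delta)\cdot\Gamma=0$, so $\Gamma$ is rational and $\Delta\cdot\Gamma=2$. In that case $K_{\Wb}+\Delta$ is $\mathbb Q$-linearly equivalent to the pull-back of an ample divisor plus an effective divisor.

Now let $\pi\colon W'\to W$ be finite and surjective. After blowing up $\Wb'$, it extends to the log models. A general fibre $\Gamma'$ of $\rho'$ is rational, and the logarithmic ramification formula gives
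\[
\pi^*(K_{\Wb}+\Delta)\cdot\Gamma'\leq(K_{\Wb'}+\Delta')\cdot\Gamma'\leq0.
\]
In either case, $\rho\circ\pi$ must contract $\Gamma'$.
\end{proof}

\section{The branch at infinity of a periodic curve}\label{sec:branch}

In this section and the next, $F=(P,Q)$ denotes the \emph{second iterate} of a regular map, and $d$ denotes its degree. Every finite totally invariant set of $F_\infty$ then consists of fixed points.

Let $C$ be periodic, and choose $N$ such that $F^{\circ N}$ fixes $C$ and each of its places at infinity. For such a place, consider the larger of the pole orders of $x$ and $y$. By regularity, $F$ multiplies it by $d$. So the local degree of $F^{\circ N}|_C$ is $d^N$, and Lemma~\ref{lem:places} applies. We fix a place $\fp$ at which this pole order takes its largest value $D$, with the parameter $1/z$ of that lemma. Note that $\deg C\leq2D$.

\begin{lemma}\label{lem:contract}
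Let $1\leq w_1\leq w_2\leq d$ be integers, and substitute $x=vu^{-w_1}$, $y=u^{-w_2}$. Suppose that the branch of $C$ at $\fp$ lifts to a germ through a point $(u,v)=(0,p_0)$, and that near the orbit $(0,p_j)$, $j\geq0$, of this point $F$ lifts to a holomorphic map
\[
\tilde F(u,v)=\bigl(u^d\cdot\mathrm{unit},\ f(v)+O(u)\bigr),
\]
with $f$ rational of degree $d$. If no $p_j$ lies in a finite totally invariant set of $f$, then $\deg C\leq B_0(d)$, a constant depending only on $d$.
\end{lemma}

\begin{proof}
The branch has finitely many lifts, so we may replace the germ by a lift that is periodic under $\tilde F$. Parametrize it by $(u_0,v_0)$, and put $(u_j,v_j)=\tilde F^{\circ j}(u_0,v_0)$. Let $e_j$ be the local degree of $f$ at $p_j$. Since $f$ has at most two totally ramified points and the cycle is not totally invariant, one of any three consecutive $e_j$ is less than $d$.

The sequence $\rho_j=\ord(v_j-p_j)/\ord(u_j)\in(0,\infty]$ is periodic. If $\rho_j<1/d$, then $\rho_{j+1}=e_j\rho_j/d\leq\rho_j$, and repeating this contradicts periodicity. So $\rho_j\geq1/d$ for every $j$.

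For $n\geq2$, consider the ideal $J=(v\circ\tilde F^{\circ n}-p_n,\ u^{d^{n-1}})$ of $\C[[u,v-p_0]]$. Its elements vanish on the germ to order at least $d^{n-1}\ord(u_0)$, and its colength is
\[
e_0\cdots e_{n-1}d^{n-1}\leq \lambda_n:=d^{2n-1}(1-1/d)^{\lfloor n/3\rfloor}.
\]
Choose $n$, depending only on $d$, such that $r=\lceil\sqrt{2\lambda_n}\,\rceil$ satisfies $2r<d^{n-2}$. The polynomials $R(x,y)$ of degree at most $r$ form a space of dimension greater than $\lambda_n$, and each $R/y^r$ is a polynomial in $u,v$. Hence $R/y^r\in J$ for some $R\neq0$. Since $y$ has a pole of order $D$ at $\fp$, we get
\[
\ord_\fp R\geq(d^{n-1}/w_2-r)D>rD.
\]
At the other place at infinity, if there is one, $R$ has a pole of order at most $rD$. So $R$ vanishes on $C$, and $\deg C\leq r$.
\end{proof}

Let $I$ be a compact interval with distinct rational endpoints, and put
\[
\Lambda=\{(n_1,n_2)\in\Z^2:\ sn_1+n_2\leq0\text{ for all }s\in I\}.
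\]
This is a finitely generated monoid. We call $F$ \emph{adapted to $I$} if $P=x^d(1+\epsilon_1)$ and $Q=y^d(1+\epsilon_2)$, where all exponents of $\epsilon_1,\epsilon_2$ lie in $\Lambda\setminus\{0\}$. Let $\C[[\Lambda]]$ be the ring of formal series in $Z=(Z_1,Z_2)$ with exponents in $\Lambda$, and let $\mathfrak m$ be its maximal ideal. For an adapted $F$ there is a unique
\[
\Psi=(Z_1e^{\lambda_1},Z_2e^{\lambda_2}),\quad\lambda_i\in\mathfrak m,\qquad\text{with}\qquad F(\Psi(Z))=\Psi(Z^d).
\]
Indeed, the equations $d\lambda_i(Z)=\lambda_i(Z^d)-\log(1+\epsilon_i(\Psi))$ define an $\mathfrak m$-adic contraction. The coefficients of $\Psi$ are polynomials in those of $F$, and $\Psi$ has an inverse of the same form. For $\xi\in\Gm^2$ and $\ba\in\Z^2$ we write $\xi z^{\ba}=(\xi_1z^{a_1},\xi_2z^{a_2})$.

\begin{proposition}\label{prop:branch}
Suppose that $\deg C>B_0(d)$. In suitable affine coordinates, $F$ is adapted to an interval $I$ such that either
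\begin{itemize}
\item[(A)] $I=[s_0,1]$, where $0\leq s_0<1$ has denominator at most $d$, and $\deg(P-x^d)<d$; or
\item[(B)] $I=[-2,0]$ and $P=x^d$.
\end{itemize}
The expansion of $(x,y)$ at $\fp$ is $\gamma(z)=\Psi(\xi z^{\ba})$, where $\xi^{d^N}=\xi$, the integers $a_1,a_2$ are coprime, $|a_1|\leq a_2=D$, and $a_1/a_2$ is interior to $I$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:contract} with $w_1=w_2=1$, in general linear coordinates. It shows that the centre of $\fp$ is a totally invariant fixed point of $F_\infty$. Move this point to $[x:y]=[0:1]$ and rescale, so that $\deg(P-x^d)<d$ and $y^d$ has coefficient $1$ in $Q$. Let $a_1,a_2$ be the degrees of $x,y$ as series in $z$. Then $a_1<a_2=D$. Let $s_0$ be the maximum of $0$ and the numbers $j/(d-i)$, for the monomials $x^iy^j$ of $P-x^d$. Then $F$ is adapted to $[s_0,1]$, and we take this interval if $a_1/a_2>s_0$.

Suppose that $a_1/a_2\leq s_0$ and $s_0=w_1/w_2>0$, in lowest terms. In the chart of Lemma~\ref{lem:contract}, $\tilde P=u^{dw_1}P$ and $\tilde Q=u^{dw_2}Q$ are polynomials, with $\tilde Q(0,v)=1$. Thus $F$ lifts to $(u^d\tilde Q^{-1/w_2},\tilde P\tilde Q^{-w_1/w_2})$, and $v$ is finite on the branch. The monic polynomial $f=\tilde P(0,v)$ differs from $v^d$, and it has no term $v^{d-1}$ because $w_2\geq2$. It therefore has no non-empty finite totally invariant subset of $\C$. This contradicts Lemma~\ref{lem:contract}.

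Suppose that $a_1/a_2\leq s_0=0$. Then $P\in\C[x]$, and $x$ is regular at $\fp$. Since $C$ is not a line, $x$ has a pole at a second place, and it is a polynomial in $1/z$. By \eqref{eq:unique} at that place, $\psi_P$ is a polynomial. After a translation, $P=x^d$ and $x$ is a multiple of $z^{-m}$ with $1\leq m\leq D$. This gives (B).

In both remaining cases $a_1/a_2$ is interior to $I$, so $\Psi^{-1}$ can be evaluated on the expansion of $(x,y)$. The two resulting series satisfy $\phi(z^{d^N})=\phi(z)^{d^N}$, so they are monomials. Their exponents are coprime because $1/z$ is a local parameter.
\end{proof}

The curve $F^{\circ j}(C)$ is parametrized by $\gamma_j(z)=\Psi(\xi^{d^j}z^{\ba})$, and $F(\gamma_j(z))=\gamma_{j+1}(z^d)$. If $C$ has one place at infinity, so does each $F^{\circ j}(C)$. Its normalization then has a unique coordinate $t_j=z+O(1/z)$, since $a_1,a_2$ are coprime, and
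\begin{equation}\label{eq:hj}
t_{j+1}(z^d)=h_j(t_j(z)),\qquad j\in\Z/N\Z,
\end{equation}
for monic polynomials $h_j$ of degree $d$.

Let $X_n$ be the smooth projective curve whose function field is generated by the coordinates of $\gamma(\zeta z)$, $\zeta\in\mu_{d^n}$. Let $\Sigma_n$ be the set of their poles.

\begin{lemma}\label{lem:Xn}
The genus of $X_n$ and $|\Sigma_n|$ are bounded in terms of $d$ and $n$. If $C$ has one place at infinity, then a finite group of automorphisms of $X_n$, containing the maps $z\mapsto\zeta z$, permutes the pairs $\gamma(\zeta z)$ and is transitive on $\Sigma_n$. In this case $t_0$ has simple poles on $\Sigma_n$.
\end{lemma}

\begin{proof}
If $C$ has two places at infinity, then $X_n=\bP^1$ and $\Sigma_n=\{0,\infty\}$. Otherwise $\gamma$ is polynomial in $t_0$, and the series $t_0(\zeta z)$ are the $d^n$ solutions of $h_{n-1}\circ\cdots\circ h_0(t)=t_n(z^{d^n})$. So $X_n$ is the Galois closure of a polynomial of degree $d^n$, and $\Sigma_n$ is its fibre over $\infty$. We take the Galois group.
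\end{proof}

\section{Proof of Theorem~\ref{thm:degree}}\label{sec:proofdegree}

\subsection{A generic sequence of counterexamples}

Suppose that the theorem fails. Then there are pairs $(F_\nu,C_\nu)$ as in Proposition~\ref{prop:branch}, with data $\xi_\nu,\ba_\nu$ and $D_\nu\to\infty$, for which neither (a) nor (b) holds. Here $F_\nu$ plays the role of the second iterate. Passing to a subsequence, we may assume that:
\begin{itemize}
\item[(i)] $I$ is independent of $\nu$, and the $F_\nu$ lie in an irreducible variety $S$ of maps, every proper closed subset of which contains $F_\nu$ for only finitely many $\nu$;
\item[(ii)] the slopes $a_{\nu,1}/a_{\nu,2}$ tend strictly monotonically to some $s\in I\cap[-1,1]$;
\item[(iii)] for each $n$, the class of $\ba_\nu$ modulo $d^n$ is eventually constant.
\end{itemize}

Let $k$ be an algebraic closure of $\C(S)$. It is isomorphic to $\C$, so Section~\ref{sec:tools} applies over $k$. Let $F$ be the generic map of $S$, and write its series as $\Psi=(x,y)$. Finitely many elements of $k$ become regular functions when $S$ is replaced by a suitable generically finite cover of an open subset. Almost all $F_\nu$ lift, and (i) persists. We make such replacements without comment.

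Consider a series $G\in k[[\Lambda]][Z_1^{\pm1},Z_2^{\pm1}]$ with coefficients regular on $S$. Its \emph{specialization} $G_\nu\in\C((1/z))$ is obtained by evaluating the coefficients at $F_\nu$ and putting $Z=\xi_\nu z^{\ba_\nu}$. Give $Z_1,Z_2$ the weights $s,1$, and let $\wt G$ be the largest weight of a monomial of $G$. Thus $x$ and $y$ have weight at most $1$.

\begin{lemma}\label{lem:special}
If $G\neq0$, then $G_\nu\neq0$ for large $\nu$, and $\deg G_\nu=(\wt G+o(1))D_\nu$. Finitely many $k$-linearly independent series have $\C$-linearly independent specializations for large $\nu$. These statements are uniform in the choice of $\xi_\nu$.
\end{lemma}

\begin{proof}
By (ii), the eventual sign of $\ba_\nu\cdot\bn$ defines a total order on $\Z^2$ which refines the weight. Since $\Lambda$ is finitely generated, the support of $G$ is covered by finitely many sets $\bn_j+\Lambda$, with $\bn_j$ in the support. Let $\bn$ be the largest $\bn_j$. As $\ba_\nu$ is negative on $\Lambda\setminus\{0\}$, (i) gives $\deg G_\nu=\ba_\nu\cdot\bn$ for large $\nu$. For the second statement, choose a basis of the span with distinct leading exponents.
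\end{proof}

By (iii), the group $A_n=\{\zeta^{\ba_\nu}:\zeta\in\mu_{d^n}\}\subset\Gm^2$ is independent of $\nu$ for large $\nu$. It has order $d^n$, and $A=\bigcup_nA_n$ is divisible. Put
\[
\cO_n=k[x(\alpha Z),y(\alpha Z):\alpha\in A_n],\qquad W_n=\operatorname{Spec}\cO_n.
\]
Since $F^{\circ n}(\Psi(\alpha Z))=F^{\circ n}(\Psi(Z))$, the surface $W_n$ is finite over $W_0=\bA^2$. Both the inclusion and the substitution $\sigma\colon Z\mapsto Z^d$ are finite embeddings $\cO_n\to\cO_{n+1}$. The pairs $\Psi(\alpha Z)$ specialize to the generators of the curve $X_{n,\nu}$ attached to $C_\nu$ in Lemma~\ref{lem:Xn}.

Suppose that $s$ is an endpoint of $I$. Then $s=w_1/w_2\in[0,1]$, in lowest terms. If $s=1$, we interchange the two coordinates. The part of highest weight of $F$ is now $(P_s,y^d)$, and $f(x)=P_s(x,1)$ is monic of degree $d$. Put
\[
Z_1=YT^{w_1},\qquad Z_2=T^{w_2},\qquad U=Z_1^{w_2}Z_2^{-w_1}=Y^{w_2}.
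\]
The monomials of weight zero are the powers of $U$. We have
\begin{equation}\label{eq:levels}
x=T^{w_1}\Bigl(\psi_f(Y)+\sum_{l\geq1}b_l(Y)T^{-l}\Bigr),\quad
y=T^{w_2}\Bigl(1+\sum_{l\geq1}c_l(Y)T^{-l}\Bigr),
\end{equation}
and \emph{all $b_l,c_l$ lie in $k(\psi_f(Y))$}. Indeed, this field is stable under $Y\mapsto Y^d$, and the functional equation expresses first $dc_l$, and then $f'(\psi_f)b_l$, as a polynomial in the preceding coefficients and their values at $Y^d$.

We distinguish two cases.

\textbf{Case 1:} one of the following holds.
\begin{itemize}
\item[(1a)] $s$ is interior to $I$.
\item[(1b)] $s$ is an endpoint, and $f$ is not disintegrated.
\item[(1c)] $s$ is an endpoint, and the character $U$ is trivial on $A$.
\end{itemize}

\textbf{Case 2:} $s$ is an endpoint, $f$ is disintegrated, and $U$ is non-trivial on $A$.

We show that Case 1 leads to (a), and Case 2 to (b), for infinitely many $\nu$. Either conclusion is a contradiction.

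\subsection{Case 1}

Consider the parts of $x$ and $y$ of weight at least $-5$. In (1a) they are Laurent polynomials. In (1b) they become Laurent polynomials after multiplication by some non-zero $L\in k[U]$, by \eqref{eq:levels}. In (1c) they have finitely many homogeneous components, each an eigenvector for $A$. Take $L=1$ in (1a) and (1c). In all three situations there is a finite-dimensional $A$-stable space $\mathcal E$ of series of weight at most $1$ with
\begin{equation}\label{eq:tame}
Lx,\ Ly\in\mathcal E+\{\wt<-5\}.
\end{equation}

\begin{lemma}\label{lem:wronskian}
If every $C_\nu$ has one place at infinity, then the fields $k(W_n)$ are eventually constant.
\end{lemma}

\begin{proof}
Let $\theta_1,\dots,\theta_J$ be any of the generators of $\cO_n$, with $\theta_j$ a coordinate of $\Psi(\alpha_jZ)$, and let $V$ be the span of the products $\theta_i\theta_j$ with $i<j$. Multiply $V$ by the weight zero series $\prod_jL(\alpha_jZ)$. By \eqref{eq:tame}, the result lies, modulo terms of weight less than $-4$, in a space of dimension at most $(J\deg_UL+1)(\dim\mathcal E)^2$. So the elements of weight less than $-4$ have codimension at most $cJ$ in $V$, where $c$ does not depend on $n$, $J$ or the $\theta_j$.

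Fix $J$ such that $M=\binom J2$ satisfies $3M>5cJ$. If the fields do not stabilize, we can fix $n$ and choose $\theta_j\notin k(\theta_1,\dots,\theta_{j-1})$ for all $j\leq J$. Then $\dim V=M$. For large $\nu$, the specialization $V_\nu$ is an $M$-dimensional space of functions on $X_{n,\nu}$. They are regular outside $\Sigma_{n,\nu}$, and their poles have order at most $2D_\nu$.

The group of Lemma~\ref{lem:Xn} moves any point of $\Sigma_{n,\nu}$ to the place $z=\infty$. In doing so it replaces $(\theta_j)$ by another of the finitely many $J$-tuples of generators. By the first paragraph and Lemma~\ref{lem:special}, at each point of $\Sigma_{n,\nu}$ a subspace of $V_\nu$ of codimension at most $cJ$ vanishes to order at least $3D_\nu$.

The Wronskian of a basis of $V_\nu$ is a non-zero rational section of the $\binom M2$-th power of the canonical bundle, and a change of basis multiplies it by a constant. It is regular outside $\Sigma_{n,\nu}$. At each point of $\Sigma_{n,\nu}$ its order is at least
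\[
3D_\nu(M-cJ)-2D_\nu cJ-\tbinom M2,
\]
which tends to infinity with $\nu$. This is impossible, since $X_{n,\nu}$ has bounded genus.
\end{proof}

\begin{lemma}\label{lem:laurent}
After passing to a subsequence, $x_\nu$ and $y_\nu$ are Laurent polynomials with all exponents at least $-D_\nu$.
\end{lemma}

\begin{proof}
This is clear if $C_\nu$ has two places at infinity, by the choice of $\fp$. So we may assume that Lemma~\ref{lem:wronskian} applies, and that the fields stabilize at $n_0$. Fix $n$ large in terms of $d$ and $n_0$. For large $\nu$, Lemma~\ref{lem:special} gives $X_{n,\nu}=X_{n_0,\nu}$. The genus of this curve is bounded independently of $n$, and it has an automorphism $z\mapsto\zeta z$ of order $d^n$ with a fixed point. So it is rational, and the group of Lemma~\ref{lem:Xn} is cyclic or dihedral. Hence $\Sigma_{n,\nu}$ consists of fixed points of this automorphism.

Choose a coordinate $\tau=z+\cdots$ with $\tau(\zeta z)=\zeta\tau(z)$. Then $\tau=z(1+O(z^{-d^n}))$, and $t_0$ is a linear combination of $\tau,1,\tau^{-1}$. Since Lemma~\ref{lem:special} is uniform in $\xi_\nu$, this applies at once to all the curves in the cycle of $C_\nu$. Thus
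\[
t_j=\ell_j+O(z^{1-d^n}),\qquad \ell_j=z+\kappa_j/z,\quad \kappa_j\in\C,
\]
for every $j$. By \eqref{eq:hj}, $h_j(\ell_j(z))-\ell_{j+1}(z^d)$ has degree at most $d-d^n<-d$. It has no exponent below $-d$, so it is zero. Therefore $t_0$ and $\ell_0$ are both the B\"ottcher series of $h_{N-1}\circ\cdots\circ h_0$, and they are equal. Finally, $x_\nu,y_\nu$ are polynomials in $t_0$ of degree at most $D_\nu$.
\end{proof}

We now show that the series $\Psi$ of $F_\nu$ is a pair of Laurent polynomials for large $\nu$. Let $G$ be $x$ or $y$.

In (1a) and (1b), write $LG=G'+G''$, where $G'$ is the Laurent polynomial formed by the terms of weight at least $-5$. By Lemma~\ref{lem:laurent}, $G''_\nu=L_\nu G_\nu-G'_\nu$ has no exponent below $-(5+o(1))D_\nu$. Lemma~\ref{lem:special} forces $G''=0$, so $\Psi$ is rational. Since $F$ is finite, the polar set of $\Psi$ in $\Gm^2$ equals its preimage under $Z\mapsto Z^d$. It is thus stable under the Zariski dense group $\mu_{d^\infty}^2$, and so it is empty.

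In (1c), $A$ is an infinite subgroup of the one-dimensional torus $\ker U$. Hence it acts by distinct characters on homogeneous components of distinct weights. Given a non-zero component of $G$, take $n$ so large that it is the top component of the projection of $G$ to its $A_n$-eigenspace. This projection specializes to a linear combination of the $G_\nu(\zeta z)$. By Lemmas~\ref{lem:laurent} and~\ref{lem:special}, the weight of the component is at least $-1$. So $G$ has finitely many components, and for large $n$ each is itself such a projection. Each therefore specializes to a Laurent polynomial. Distinct monomials of the same weight specialize to distinct powers of $z$, so only finitely many coefficients of $G$ are non-zero at $F_\nu$.

The series $\Psi$ of $F_\nu$ thus defines a morphism $\Pi\colon\Gm^2\to\bA^2$. It is dominant because $\Psi$ is formally invertible, and Proposition~\ref{prop:branch} gives (a).

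\subsection{Case 2}

Here the interval is of type (A), and $m_\nu=\deg U_\nu$ satisfies $0<m_\nu=o(D_\nu)$. Since $f\in x^dk[x^{-w_2}]$, there is a monic polynomial $\bar f$ with $\bar f(x^{w_2})=f(x)^{w_2}$. Then $\psi_{\bar f}(U)=\psi_f(Y)^{w_2}$, so $\bar f$ is disintegrated by Theorem~\ref{thm:BB}. Put $v=x^{w_2}/y^{w_1}$. By \eqref{eq:levels},
\begin{equation}\label{eq:yv}
\wt(y/Z_2-1)\leq-1/w_2,\qquad \wt\bigl(v-\psi_{\bar f}(U)\bigr)\leq-1/w_2.
\end{equation}

\begin{lemma}\label{lem:notbig}
If $(\Wb,\Delta)$ is a log model of $W_n$, then $K_{\Wb}+\Delta$ is not big.
\end{lemma}

\begin{proof}
Otherwise Theorem~\ref{thm:jets} gives a non-zero section $\omega$ of $E_{r,m}(\log\Delta)\otimes\mathcal A^{-1}$. Spread these objects out over $S$. By Lemma~\ref{lem:special}, for large $\nu$ the image of $X_{n,\nu}$ is not contained in the specialization of any given proper closed subset of $W_n$. We obtain morphisms $\phi_\nu\colon X_{n,\nu}\to\Wb_\nu$ with $\phi_\nu^{-1}(\Delta_\nu)\subset\Sigma_{n,\nu}$. The degree of $y$ on $X_{n,\nu}$ tends to infinity, and hence so does $\deg\phi_\nu^*\mathcal A$.

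The pull-back $\phi_\nu^*\omega$ is a section of $E_{r,m}(\log\Sigma_{n,\nu})\otimes\phi_\nu^*\mathcal A^{-1}$. This bundle has a filtration whose quotients are line bundles
\[
\cO\bigl(j(K_{X_{n,\nu}}+\Sigma_{n,\nu})\bigr)\otimes\phi_\nu^*\mathcal A^{-1},\qquad 0\leq j\leq m.
\]
By Lemma~\ref{lem:Xn} they have negative degree for large $\nu$. So $\omega$ vanishes on all jets of $X_{n,\nu}$.

Write $\omega$ as a polynomial in the derivatives of $\log y$ and $v$, with coefficients in $k(W_n)$. Take its norm to $k(y,v)$ and clear denominators. By the chain rule, we can rewrite the derivatives of $v$ in terms of those of $\log y$ and of $\partial v,\dots,\partial^rv$, where $\partial=y\,d/dy$. This substitution is birational, and the derivatives of $\log y$ can be chosen freely by reparametrizing a curve. Taking a non-zero coefficient, we obtain a polynomial $R\neq0$ over $k$ such that
\begin{equation}\label{eq:ode}
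R(y,v,\partial v,\dots,\partial^rv)=0\quad\text{on }C_\nu\text{ for all large }\nu.
\end{equation}

Put $\varepsilon=1/(2w_2)$ and $\psi^{[j]}=(U\,d/dU)^j\psi_{\bar f}(U)$. By \eqref{eq:yv} and Lemma~\ref{lem:special}, on $C_\nu$ we have $\partial=a_{\nu,2}^{-1}(1+O(z^{-\varepsilon D_\nu}))\,z\,d/dz$, and so
\[
\partial^jv_\nu=(m_\nu/a_{\nu,2})^j\,\psi^{[j]}_\nu+O(z^{m_\nu-\varepsilon D_\nu}).
\]
Let $R_0$ be the leading coefficient of $R$ as a polynomial in $y$. By \eqref{eq:ode}, its value at the series $(m_\nu/a_{\nu,2})^j\psi_\nu^{[j]}$ has degree at most $-\varepsilon D_\nu+O(m_\nu)$ in $z$. Its degree as a series in $U$ therefore tends to $-\infty$.

This value is a non-trivial linear combination of a fixed finite set of monomials in the $\psi_\nu^{[j]}$. The corresponding monomials in the $\psi^{[j]}$ are linearly independent over $k$, by Theorem~\ref{thm:BB}. So some maximal minor of the matrix of their Laurent coefficients in $U$ is non-zero, and it remains non-zero at $F_\nu$ for large $\nu$. This bounds the degree in $U$ from below, a contradiction.
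\end{proof}

The weight defines a valuation on $k(W_n)$ at which $y$ has a pole. By \eqref{eq:yv}, its residue field contains $\psi_{\bar f}(\beta U)$ for all $\beta\in U(A_n)$. Hence it corresponds to a component $E$ of the boundary of a log model. The group $U(A)$ is non-trivial and divisible, so Lemma~\ref{lem:genus} shows that $E$ has genus at least $2$ for large $n$. We consider only such $n$.

Lemmas~\ref{lem:notbig} and~\ref{lem:fibration} now give a fibration of $W_n$. Let $\cB_n\subset k(W_n)$ be the function field of its base. Its non-zero elements have weight zero, since $E$ is horizontal. The last assertion of Lemma~\ref{lem:fibration} gives
\begin{equation}\label{eq:base}
\cB_n\subset\cB_{n+1},\qquad\sigma(\cB_n)\subset\cB_{n+1}.
\end{equation}

Let $\Omega$ be the algebraic closure of $k(\psi_f(Y))$ in $k((1/Y))$. Each $\alpha\in A$ is induced by a substitution
\begin{equation}\label{eq:lift}
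(Y,T)\mapsto(\beta Y,\lambda T),\qquad\beta,\lambda\in\mu_{d^\infty},\quad\beta^{w_2}=U(\alpha),
\end{equation}
and infinitely many $\beta$ occur. These substitutions preserve $\Omega$, as does $\sigma\colon(Y,T)\mapsto(Y^d,T^d)$. By \eqref{eq:levels}, $k(W_n)\subset\Omega((1/T))$.

\begin{lemma}
We have $\cB_n\subset\Omega$.
\end{lemma}

\begin{proof}
Suppose that $p=p_0(Y)+p_l(Y)T^{-l}+\cdots\in\cB_n$, with $l\geq1$ and $p_l\neq0$. Then $p_0\notin k$, since otherwise $p-p_0\in\cB_n$ would have negative weight. By \eqref{eq:base}, $R(p,\sigma p)=0$ for an irreducible polynomial $R$ over $k$ involving both variables. Now $\sigma p=p_0(Y^d)+O(T^{-dl})$. The coefficients of $T^0$ and $T^{-l}$ show that both $R$ and its partial derivative in the first variable vanish at $(p_0(Y),p_0(Y^d))$. This is impossible at a generic point of the curve $R=0$.
\end{proof}

Let $\cN_n\subset\Omega((1/T))$ be the normalization of the $\Omega$-algebra generated by $\cO_n$. Since $\Omega$ is algebraic over $\cB_n$, its fraction field is the function field of the generic fibre of the fibration, extended to $\Omega$. So it has genus $0$ and at most two geometric places at infinity. One of them is the $\Omega$-rational place $T=\infty$, and it is unramified in $\Omega((1/T))$ because $w_1,w_2$ are coprime. Therefore either
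\[
\cN_n=\Omega[\chi],\ \ \chi=T+O(T^{-1}),\qquad\text{or}\qquad\cN_n=\Omega[\chi^{\pm1}],\ \ \chi=T+O(1).
\]
In the first ring $\chi$ is the only element with this expansion, and in the second it is the only such unit. Hence the increasing sequence $\cN_n$ is eventually constant, say equal to $\cN$. This ring is stable under $\sigma$ and the substitutions \eqref{eq:lift}.

By uniqueness, $\chi(\beta Y,\lambda T)=\lambda\chi(Y,T)$. So every non-zero coefficient of $\chi$ is an eigenvector of $Y\mapsto\beta Y$ for infinitely many $\beta$, and is a monomial in $Y$. It also lies in $\Omega$, so it is constant by Theorem~\ref{thm:BB}. Thus $\chi\in k((1/T))$. Since $\sigma\chi\in\cN$, comparing coefficients gives $\sigma\chi=g(\chi)$ for a monic $g\in k[x]$ of degree $d$. When $\cN=\Omega[\chi^{\pm1}]$, we have $g=x^d$, because $\sigma\chi$ is a unit. In either case $\chi=\psi_g(T)$.

Expanding $x$ and $y$ in powers of $\chi$ and using \eqref{eq:levels}, we obtain
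\[
\Psi=\Pi\bigl(\psi_f(Y),\psi_g(T)\bigr).
\]
Here $\Pi$ is rational in the first variable, and polynomial or Laurent polynomial in the second, according to the form of $\cN$. It is dominant, and $F\circ\Pi=\Pi\circ(f\times g)$. The values of the first variable along which $\Pi$ has a pole form a finite totally invariant subset of $k$ for $f$. This set is empty because $f$ is disintegrated.

Now specialize. For large $\nu$, the map $\Pi_\nu$ is dominant. The polynomial $f_\nu$ is disintegrated, since its B\"ottcher series has more than three terms. After replacing $z$ by $z^{w_2}$, the branch of $C_\nu$ is the image under $\Pi_\nu$ of
\[
\bigl(\psi_{f_\nu}(\xi'z^{m_\nu}),\ \psi_{g_\nu}(\xi''z^{a_{\nu,2}})\bigr),
\]
where $\xi',\xi''$ can be taken to be roots of unity of order prime to $d$. This branch lies in $\Pi_\nu^{-1}(C_\nu)$. Its closure is therefore a curve, which is periodic under $f_\nu\times g_\nu$ and has non-constant coordinates. If $g_\nu$ were not disintegrated, $\psi_{f_\nu}$ would be algebraic, contrary to Theorem~\ref{thm:BB}. In particular $\cN=\Omega[\chi]$, and $\Pi_\nu$ is a polynomial map. This gives (b) and completes the proof of Theorem~\ref{thm:degree}.

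\section{Proof of Theorem~\ref{thm:split}}\label{sec:split}

Write $\varphi=f_1\times\cdots\times f_n$. After conjugating, we may assume that each $f_i$ is monic.

\textbf{Case 1:} $V$ is a curve. Choose $N$ such that $\varphi^{\circ N}$ fixes $V$ and its places at infinity. At a pole of $x_i$, the induced map has local degree $(\deg f_i)^N$. By Lemma~\ref{lem:places}, all the $f_i$ have the same degree $\delta\leq d$. If there were two places at infinity, \eqref{eq:unique} would make some $\psi_{f_i}$ a Laurent polynomial. So there is only one, and there
\begin{equation}\label{eq:param}
x_i=\psi_{f_i}(\xi_iz^{a_i}),\qquad a_i\geq1,\quad\gcd(a_1,\dots,a_n)=1,\quad\xi_i^{\delta^N-1}=1.
\end{equation}
The group $\mu'$ of roots of unity of order prime to $\delta$ is divisible. Rescaling $z$ and enlarging $N$, we may therefore assume that $\xi_1=1$.

The series $x_{ij}=\psi_{f_i}(\xi_i^{\delta^j}z^{a_i})$, for $1\leq i\leq n$, parametrize $\varphi^{\circ j}(V)$. Since $x_{1j}$ does not depend on $j\in\Z/N\Z$, the algebra generated by all the $x_{ij}$ has dimension one. Moreover $x_{i,j+1}(z^\delta)=f_i(x_{ij}(z))$. By Lemma~\ref{lem:ring}, all the $x_{ij}$ are polynomials in $\psi_h$, for a single disintegrated $h$ of degree $\delta$.

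Choose $\omega_i\in\mu'$ with $\omega_i^{a_i}=\xi_i^{\delta-1}$. Then $x_{i0}(\omega_iz)=x_{i1}(z)$, so $\psi_h(\omega_iz)$ is algebraic over $\C(\psi_h(z))$. The same holds for every element of the cyclic group generated by the $\omega_i$. By Lemma~\ref{lem:symmetry}, this group has order $m\leq\delta-1$. Thus $\eta=(\xi_i^{\delta-1})_i\in\Gm^n$ satisfies $\eta^m=1$, and
\[
\xi^{\delta^j}=\xi\,\eta^{1+\delta+\cdots+\delta^{j-1}}
\]
takes at most $m$ values. Hence the period of $V$ is at most $d-1$.

\textbf{Case 2:} $V$ has arbitrary dimension $r$. By the Medvedev--Scanlon classification \cite{MS}, in the form given in \cite[Lemma~4.2]{BGT}, the coordinates can be partitioned into $r$ blocks so that $V$ is a product of periodic curves, one for each block. The period of $V$ is the least common multiple of their periods. A block with one coordinate contributes $1$, and at most $\min\{r,n-r\}$ blocks have more. Case 1 gives the required form.

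For the converse, let $1\leq m\leq d-1$, let $\zeta$ be a root of unity of order $m$, and put $f=x^{m+1}+x$. Both $f$ and $\zeta f$ are disintegrated, as each has a fixed point whose multiplier is a root of unity. The map $f\times\zeta f$ sends the line $y=\zeta^jx$ to $y=\zeta^{j+1}x$, so the diagonal has period $m$. Take the product of these examples for $m_1,\dots,m_\ell$. If $2r\leq n$, repeat one coordinate, with its polynomial, $n-2r$ more times. If $2r>n$, add $2r-n$ free coordinates with the polynomial $x^2+x$. The result has dimension $r$ in $\bA^n$ and period $\lcm(m_1,\dots,m_\ell)$. This proves Theorem~\ref{thm:split}.

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:gap}}

Let $F$ again be any regular map of degree $d$. The push-forward $F_*\colon\bD_M\to\bD_{dM}$ is induced by the norm. It is a finite morphism, given by forms of degree $d^2$ that depend algebraically on $F$. Multiplication by an integer $e\geq1$ is a closed immersion $\bD_M\to\bD_{eM}$, given by forms of degree $e$. Since $F_*$ carries invariant families to invariant families, all curves in the cycle of an isolated curve are isolated.

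\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be an isolated periodic curve.

\textbf{Case 1:} all curves in the cycle of $C$ have degree at most $B(d)$. Put $M=B(d)!$ and
\[
\mathcal Z_F=\{\Gamma\in\bD_M:\ (F^{\circ j})_*\Gamma\in d^j\,\bD_M\text{ for all }j\geq1\}.
\]
These sets are the fibres of a closed subset of the product of $\bD_M$ with the variety of regular maps of degree $d$. So the number of irreducible components of $\mathcal Z_F$ is at most a constant $c_1(d)$.

The map $\tau=d^{-1}F_*$ is a finite self-map of $\mathcal Z_F$, and $\Gamma_C=(M/\deg C)\overline C$ is a periodic point of $\tau$. Let $\mathcal Z^+$ be the union of the components of positive dimension. The closed sets $\tau^{\circ j}(\mathcal Z^+)$ decrease, and so they stabilize. The components of the limit have positive dimension and are permuted by $\tau$, so they are invariant families. They contain every periodic point in $\mathcal Z^+$. Hence $\Gamma_C$ is an isolated point of $\mathcal Z_F$. There are thus at most $c_1(d)$ curves in this case, and in particular their periods are at most $c_1(d)$.

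\textbf{Case 2:} some curve in the cycle, which we may take to be $C$, has degree greater than $B(d)$. We apply Theorem~\ref{thm:degree}, and put $\delta=d^2$.

Suppose that (a) holds, so that $C$ is parametrized by $\Pi(\xi z^{\ba})$. For $\lambda\in\Gm^2$, let $\Gamma_\lambda$ be the push-forward of $\bP^1$ under $z\mapsto\Pi(\lambda z^{\ba})\in\bP^2$. Then $(F^{\circ2})_*\Gamma_\lambda=\delta\,\Gamma_{\lambda^\delta}$, so $\deg\Gamma_\lambda=\deg\Gamma_{\lambda^\delta}$. This degree is constant on a dense open set, and that set contains an iterated $\delta$-th root of any given $\lambda$. So the degree is constant, and $\lambda\mapsto\Gamma_\lambda$ is a morphism. It is non-constant because $\Pi$ is dominant. The closure of its image is an invariant family containing a multiple of $\overline C$, a contradiction.

Therefore (b) holds. By Theorem~\ref{thm:split}, the period of $C$ under $F^{\circ2}$ is at most $d^2-1$. Both assertions follow with $c(d)=\max\{c_1(d),B(d),2(d^2-1)\}$.
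\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
The first assertion follows from Theorem~\ref{thm:main}. Let $\cT$ be an invariant family, with self-map $\tau=d^{-m}(F^{\circ m})_*$. The ample bundle $\mathcal L=\cO(d^m)|_{\cT}$ satisfies $\tau^*\mathcal L\cong\mathcal L^{\otimes d^m}$. So each iterate of $\tau$ has finitely many fixed points, and the periodic points of $\tau$ are Zariski dense by \cite[Theorem~5.1]{Fak}. The components of a periodic member of $\cT$ are periodic curves or the line at infinity. If all periods of curves divided some $N$, every periodic member would be fixed by $\tau^{\circ N}$. This contradicts $\dim\cT>0$.
\end{proof}

\begin{remark}\label{rem:split}
Let $f,g$ be disintegrated, and let $C$ be a periodic curve of $f\times g$ with non-constant coordinates. By Section~\ref{sec:split}, $\deg f=\deg g$, so $f\times g$ is regular. By \eqref{eq:param} and the bound on the period, there are only finitely many such curves of each degree. Periodic members are dense in any invariant family $\cT$. Hence every member of $\cT$ is the sum of a fixed divisor and of lines through $[1:0:0]$ or $[0:1:0]$. At least one such line is present because $\dim\cT>0$. Thus $C$ is isolated.
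\end{remark}

\end{document}
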